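# Soliton Resolution for the Toda Lattice with Variable Masses

Claude

*Autonomous unpublished manuscript*

# Chapter 1. Introduction

The problem treated here goes back to computer experiments of the 1970's. We first review these and the analytical work around them.

In 1977 Nakamura and Takeno [NT] followed a soliton as it strikes one foreign particle in the lattice

$$m_n\ddot x_n=e^{x_{n-1}-x_n}-e^{x_n-x_{n+1}},\qquad n\in\mathbb Z. \tag{1.1}$$

Yajima [Y] treated the collision perturbatively, and Kubota and Odagaki [KO] computed the passage through an impure segment. One finds that the incident wave breaks into transmitted and reflected solitons and a train of small oscillations. At a light impurity some energy also stays behind in a localized vibration. The soliton resolution conjecture (see [BN] for its lattice form) predicts that a general solution ends in this way, as a sum of separating solitary waves and radiation.

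For equal masses, (1.1) has a Lax pair (Flaschka [Fl], Manakov [Ma]). The long-time behavior for decaying data was computed by Kamvissis [Ka] and by Krüger and Teschl [KT]. Recently Lin, Yan and Zhang [LYZ] lowered the decay assumption to three finite moments. For unequal masses no Lax pair is known, and Casati and Ford [CF] observed chaotic motion in short chains.

The rigorous results on non-integrable lattices that we know of concern small solutions or solutions close to solitary waves (see [FP], [Mi]). For large data, soliton resolution has been proved for a number of integrable equations, for example in [GGM], and for radial energy-critical waves ([DKM], [JL]). We know of no description of the large solutions of (1.1) with non-constant masses, even for a single heavy particle.

In this paper we prove soliton resolution for every solution of finite energy, under the following conditions.

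**The general assumptions.**

1. $0<\inf m_n\le\sup m_n<\infty$, and $m_n$ is not constant.
2. There is $n_0\in\mathbb Z\cup\{\pm\infty\}$ such that $m_{n+1}\ge m_n$ for $n<n_0$ and $m_{n+1}\le m_n$ for $n\ge n_0$.

Examples are a heavy impurity, a heavy block, an interface between two lattices, and any monotone grading. The variation of the masses may be large. The sound speeds $c_n=m_n^{-1/2}$ may tend to their limits $c_\pm$ at $\pm\infty$ arbitrarily slowly, and the lattice need not be uniform on any interval.

We use the variables

$$a_n=\tfrac12\sqrt{m_n}\,\dot x_n,\qquad \beta_n=\tfrac12(x_n-x_{n+1}),\qquad b_n=\tfrac12e^{\beta_n},\qquad u_n=(a_n,\beta_n), \tag{1.2}$$

in which (1.1) reads

$$\dot a_n=2c_n(b_{n-1}^2-b_n^2),\qquad \dot\beta_n=c_na_n-c_{n+1}a_{n+1}. \tag{1.3}$$

The energy is $H(u)=\sum e_n$, where $e_n=2a_n^2+e^{2\beta_n}-1-2\beta_n$. It is finite exactly when $u\in\ell^2$. It is conserved and controls the $\ell^2$ norm, so finite-energy solutions are global.

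For $\lambda=\pm\cosh\kappa$ with $\kappa>0$, and $\zeta\in\mathbb R$, the soliton $W(\lambda,\zeta)$ is the state

$$a_n=\frac{\pm\sinh^2\kappa}{2\cosh\kappa(n-\zeta)\cosh\kappa(n-1-\zeta)},\qquad e^{2\beta_n}=1+\frac{\sinh^2\kappa}{\cosh^2\kappa(n-\zeta)}. \tag{1.4}$$

Its velocity in the lattice $c_n\equiv1$ and its energy are

$$v(\lambda)=\pm\frac{\sinh\kappa}{\kappa},\qquad \mathcal E(\lambda)=2(\sinh\kappa\cosh\kappa-\kappa). \tag{1.5}$$

For $|\lambda|\le1$ we put $v(\lambda)=\lambda$. Then $v$ is continuous and strictly increasing on $\mathbb R$.

We obtain three results.

**I. Local energy decay.**

Theorem 2.1 shows that the energy at each site is integrable in time, for solutions of any size. In particular no oscillation can be trapped.

**II. Soliton resolution.**

The main result is Theorem 5.7. For every finite-energy solution there is a finite (possibly empty) or countable family of numbers $\lambda_j$, with $|\lambda_j|>1$ and $\sum\mathcal E(\lambda_j)\le H$, and there are positions $\zeta_j(t)$, such that the following holds as $t\to\infty$.

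- The solitons travel outwards and separate. With $\pm$ the sign of $\lambda_j$,
$$\zeta_j(t)/t\to c_\pm v(\lambda_j),\qquad |\zeta_i(t)-\zeta_j(t)|\to\infty\quad(i\ne j). \tag{1.6}$$
- The remainder $u^{[N]}(t)=u(t)-\sum_{j\le N}W(\lambda_j,\zeta_j(t))$ disperses:
$$\lim_{N\to\infty}\ \limsup_{t\to\infty}\ \sup_n|u^{[N]}_n(t)|=0. \tag{1.7}$$
- Outside the sound cone the convergence holds in the energy norm. For every $\varepsilon>0$,
$$\lim_{N\to\infty}\ \limsup_{t\to\infty}\sum_{n/t\,\notin\,[-c_--\varepsilon,\;c_++\varepsilon]}|u^{[N]}_n(t)|^2=0. \tag{1.8}$$
- The energy has a limiting distribution over velocities. There is a positive measure $\sigma_{\rm rad}$ on $[-c_-,c_+]$ such that, weakly,
$$\sum_ne_n(t)\,\delta_{n/t}\ \longrightarrow\ \sigma_{\rm rad}+\sum_j\mathcal E(\lambda_j)\,\delta_{c_\pm v(\lambda_j)}. \tag{1.9}$$

**III. The light impurity.**

Assumption 2 cannot be dropped. Theorem A.1 gives time-periodic solutions of arbitrarily small energy when one particle is lighter than the others.

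The proof of II follows the spectral data of the Lax operator along a flow which does not preserve them. This device was used for the Toda lattice driven at one end by Kaup and Neuberger [KN], and by Deift, Kriecherbauer and Venakides [DKV], who work with a time-averaged flux of spectrum. It also underlies the perturbation theory of Deift and Zhou [DZ] and the numerical study [BN].

In Chapter 3 we use the sum rules of [DK], [KS] and [NPVY] to distribute the energy of a state over the spectral axis. By I, the moments of this distribution are conserved up to an error which is integrable in time. In Chapter 5 we show that, on the scale $n\sim t$, the energy with spectral parameter $\lambda$ moves with velocity $c_\pm v(\lambda)$. A wave which stays localized can therefore carry only one value of $\lambda$, and this forces it to be a soliton. The information on the uniform lattice needed for this step is proved in Chapter 4.

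We close with three questions which we leave open.

1. *The radiation.* We give no rate in (1.7) and no asymptotic formula inside the cone. Is $\sigma_{\rm rad}$ absolutely continuous?
2. *Equal speeds.* We do not exclude $\lambda_i=\lambda_j$. Can an inhomogeneity emit two solitons of the same limiting size in the same direction?
3. *Light impurities.* Does every solution converge near the impurity to rest or to a periodic motion?

# Chapter 2. Local energy decay

The goal of this chapter is an estimate of Morawetz type (cf. [Mo]). Constants $C$ depend on the masses and on the energy.

**Theorem 2.1.** *Let the general assumptions hold, and let $u$ be a finite-energy solution. Then for all $n$ and all $\ell\ge0$,*

$$\int_0^\infty e_n\,dt\le C(1+n^2),\qquad \int_0^\infty\sum_j|c_{j+1}-c_j|\sum_{|i-j|\le\ell}e_i\,dt<\infty. \tag{2.2}$$

*In particular $u_n(t)\to0$ for every $n$.*

## 2.1 The balance of the cubic integral

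Put $\mu_n=1/m_n$, $f_n=e^{2\beta_n}$ and $\delta_n=f_n-1$. Then

$$\ddot x_n=\mu_n(\delta_{n-1}-\delta_n),\qquad \dot\delta_n=f_n(\dot x_n-\dot x_{n+1}).$$

The $f_n$ are bounded above and away from zero, and $e_n$ is comparable to $\dot x_n^2+\delta_n^2$.

For weights $\alpha_n,\alpha_n',\alpha_n''\in[0,1]$ consider

$$\mathcal V=\sum_n\Big(\tfrac13\alpha_nm_n\dot x_n^3+\delta_n(\alpha_n'\dot x_n+\alpha_n''\dot x_{n+1})\Big).$$

Clearly $|\mathcal V|\le C$. Differentiating and collecting terms, we find

$$\begin{aligned}\dot{\mathcal V}={}&\sum_nf_n\Big[(\alpha_n'-\alpha_n)\dot x_n^2+(\alpha_n''-\alpha_n')\dot x_n\dot x_{n+1}+(\alpha_{n+1}-\alpha_n'')\dot x_{n+1}^2\Big]\\&+\sum_n\Big[(\mu_{n+1}\alpha_n''-\mu_n\alpha_n')\delta_n^2+\mu_n(\alpha_n'-\alpha_{n-1}'')\delta_{n-1}\delta_n\Big].\end{aligned}\tag{2.3}$$

Fix $T>0$, write $\langle\cdot\rangle$ for the integral over $[0,T]$, and set

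$$d_n=\langle\delta_n^2\rangle,\qquad S_j=\sum_{n\ge j}(\mu_{n+1}-\mu_n)d_n.$$

List the weights in the order $\dots,\alpha_{j-1}'',\alpha_j,\alpha_j',\alpha_j'',\alpha_{j+1},\dots$ and let them jump once from $0$ to $1$. We integrate (2.3). A jump just before $\alpha_j$, or just before $\alpha_j'$, gives

$$\langle f_{j-1}\dot x_j^2\rangle,\ \ \langle f_j\dot x_j^2\rangle\ =\ -\mu_j\langle\delta_{j-1}\delta_j\rangle-S_j+O(1). \tag{2.4}$$

A jump just before $\alpha_j''$ gives

$$\mu_jd_j+S_j=\mu_{j+1}d_j+S_{j+1}=-\langle f_j\dot x_j\dot x_{j+1}\rangle+O(1). \tag{2.5}$$

Taking all weights equal to $1$ gives

$$S_{-\infty}=O(1). \tag{2.6}$$

These bounds are uniform in $j$ and $T$.

## 2.2 A convexity argument

**Lemma 2.7.** *Let $(X_i)_{i\in\mathbb Z}$ be bounded and nonnegative, with $X_i^2\le X_{i-1}X_{i+1}+K^2$ for all $i$, where $K>0$. Then $|X_{i+1}-X_i|\le K$ for all $i$.*

**Proof:** If $X_i>X_{i-1}+K$, then $X_{i-1}>0$ and

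$$X_{i+1}\ge\frac{X_i^2-K^2}{X_{i-1}}>\frac{X_i^2-K^2}{X_i-K}=X_i+K.$$

By induction the sequence is unbounded, a contradiction. The case $X_{i-1}>X_i+K$ is symmetric. ◇

**Proof of Theorem 2.1:** For $j\ge n_0$ we have $S_j\ge0$, and for $j\le n_0$ we have $S_j\ge S_{-\infty}$. Thus $S_j\ge-C$ for all $j$. Define $V_j,D_j\ge0$ by

$$V_j^2=\max\big(\langle f_{j-1}\dot x_j^2\rangle,\langle f_j\dot x_j^2\rangle\big),\qquad D_j^2=\max(\mu_j,\mu_{j+1})\,d_j.$$

By (2.4), (2.5) and the Cauchy–Schwarz inequality,

$$V_j^2\le D_{j-1}D_j-S_j+C,\qquad D_j^2\le V_jV_{j+1}+C. \tag{2.8}$$

For fixed $T$ the sequence $\dots,V_j,D_j,V_{j+1},\dots$ is bounded. By Lemma 2.7 its increments are at most $C$, independently of $T$. Returning to (2.8), we get $S_j\le C(1+V_j)$.

Let $\Sigma=\sum_n|\mu_{n+1}-\mu_n|d_n$, which is finite for finite $T$. Fix $j_0$ with $\mu_{j_0+1}\ne\mu_{j_0}$. If $n_0=\pm\infty$, then $\Sigma\le C$ by (2.6). If $n_0$ is finite, then

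$$\Sigma=2S_{n_0}-S_{-\infty}\le C(1+V_{n_0})\le C(1+D_{j_0})\le C(1+\sqrt\Sigma),$$

and again $\Sigma\le C$.

The bound on the increments also gives $\langle e_i\rangle\le C(d_j+1+|i-j|^2)$ for all $i,j$. For $j=j_0$ this is the first estimate in (2.2). Multiplying by $|\mu_{j+1}-\mu_j|$, which is summable and comparable to $|c_{j+1}-c_j|$, and summing, we obtain the second. Finally $\dot e_n$ is bounded, so $e_n(t)\to0$. ◇

# Chapter 3. The spectral distribution of the energy

In this chapter we attach to each state a positive measure on the spectral axis. We then show that its moments have local densities and currents.

## 3.1 States and local functions

Fix $E>0$ and let $\mathcal X=\{u:H(u)\le E\}$, with the topology of pointwise convergence. This space is compact and metrizable, and on it $e_n$ is comparable to $|u_n|^2$. Constants may depend on $E$. We write $(Su)_n=u_{n+1}$, and $u\mathbf 1_I$ is the state which agrees with $u$ on $I$ and vanishes elsewhere.

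Let $\Phi_t$ be the flow of the *uniform lattice*, that is, of (1.3) with $c_n\equiv1$. Gronwall's inequality, applied to $\sum2^{-|n|}|u_n-u_n'|^2$, shows that the solution of (1.3) at a fixed time depends continuously on the initial state and on the bounded sequence $(c_n)$, for pointwise convergence. In particular $\Phi_t$ is a homeomorphism of $\mathcal X$.

A *local function* is a smooth function $\rho$ of finitely many $u_j$ which vanishes at $0$ together with its first derivatives. We write $\rho(n)=\rho(n;u)=\rho(S^nu)$. The sum $\sum\rho(n)$ is continuous in the $\ell^2$ norm. If $\mathbb Z$ is partitioned into sets $I$ by cuts at the points of a set $\mathcal C$, then

$$\sum_I\Big|\sum_n\rho(n;u\mathbf 1_I)-\sum_{n\in I}\rho(n;u)\Big|\le C_\rho\sum_{i\in\mathcal C}\sum_n2^{-|n-i|}e_n, \tag{3.1}$$

because only sites within a fixed distance of a cut contribute.

The Lax operator of a state and its companion are

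$$\begin{aligned}(L\psi)(n)&=b_{n-1}\psi(n-1)+a_n\psi(n)+b_n\psi(n+1),\\(B\psi)(n)&=b_{n-1}\psi(n-1)-b_n\psi(n+1).\end{aligned}$$

Along $\Phi_t$ we have $\dot L=[B,L]$. Let $L_0$ be the operator of the zero state. For $u\in\mathcal X$ the essential spectrum of $L$ is the *band* $[-1,1]$. The rest of the spectrum consists of simple eigenvalues, and all of it lies in a fixed interval $[-\Lambda,\Lambda]$. We write $\lambda=\frac12(z+z^{-1})$ with $|z|<1$, and $\sqrt{\lambda^2-1}\sim\lambda$ at infinity.

## 3.2 The trace formulae

Suppose first that $u$ decays exponentially. We use the following facts of classical scattering theory [Te, Chapters 10 and 11]. There are finitely many eigenvalues $\lambda_j$. The reciprocal of the transmission coefficient is

$$\alpha(\lambda)=e^{-\sum\beta_n}\det\big((L-\lambda)(L_0-\lambda)^{-1}\big).$$

The function $(1-z^2)\alpha$ is analytic near the closed unit disc. On the band, $|\alpha|^{-2}=1-|R|^2$, where $R$ is the reflection coefficient. Finally, $R=0$ with the single eigenvalue $\lambda$ holds exactly for the states $W(\lambda,\zeta)$.

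Define

$$\sigma_u=\frac2\pi\sqrt{1-\lambda^2}\,\log\frac1{1-|R|^2}\,\mathbf 1_{(-1,1)}\,d\lambda+\sum_j\mathcal E(\lambda_j)\,\delta_{\lambda_j}. \tag{3.2}$$

Note that $\mathcal E(\lambda)=4\int_1^{|\lambda|}\sqrt{x^2-1}\,dx$. For a function $p$, let $g_p=p$ on the band. For $|\lambda|>1$, let $g_p(\lambda)$ be the mean of $p$ between $\operatorname{sgn}\lambda$ and $\lambda$ with respect to the weight $|x^2-1|^{1/2}$.

The next lemma is a whole-line form of the sum rules in [NPVY].

**Lemma 3.3.** *For a real polynomial $p$, expand $p(\lambda)\sqrt{\lambda^2-1}=\sum_k\gamma_k\lambda^k$ at infinity, and let $F=\sum_{k\ge1}\gamma_{k-1}\lambda^k/k$. Then*

$$\int g_p\,d\sigma_u=4\operatorname{tr}\big(F(L)-F(L_0)\big)+4\gamma_{-1}\sum_n\beta_n. \tag{3.4}$$

*The total mass of $\sigma_u$ is $H(u)$. The right side of (3.4) is the sum $Q_p(u)$ of the translates of a local function. The $g_p$ are dense in $C[-\Lambda,\Lambda]$.*

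**Proof:** The function $\mathcal D=\sqrt{\lambda^2-1}\,\log\alpha$ is analytic off $[-\Lambda,\Lambda]$ and grows at most linearly. On the band, $\operatorname{Im}\mathcal D(x+i0)=\sqrt{1-x^2}\log|\alpha|$. Off the band, it is $\pi|x^2-1|^{1/2}$ times the number of eigenvalues beyond $x$ on the same side of the band. By Cauchy's formula, $\frac14\int g_p\,d\sigma_u$ is minus the coefficient of $\lambda^{-1}$ in $p\mathcal D$. Inserting

$$\log\alpha=-\sum_n\beta_n-\sum_{k\ge1}\frac{\operatorname{tr}(L^k-L_0^k)}{k\lambda^k}$$

gives (3.4). For $p=1$ we have $F=\lambda^2/2$ and $\gamma_{-1}=-\frac12$, and the right side is $H(u)$.

The right side of (3.4) is the sum of the densities $4\big(F(L)_{nn}-F(L_0)_{nn}+\gamma_{-1}\beta_n\big)$. Since this sum is $O(H(u))$, its linear part vanishes. Hence the linear part of the density has the form $k(n)-k(n-1)$, with $k$ linear in finitely many variables. Subtracting it leaves a local function.

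If $g\in C^1$, then $g=g_p$ for the continuous function $p$ which equals $g$ on the band and $g+g'\mathcal E/\mathcal E'$ off the band. As $\|g_p\|_\infty\le\|p\|_\infty$, density follows from the Weierstrass theorem. ◇

For arbitrary $u\in\mathcal X$ we now define $\sigma_u$ as the weak limit of the measures of the truncations $u\mathbf 1_{[-N,N]}$. By Lemma 3.3 this limit exists, has mass $H(u)$, and satisfies $\int g_p\,d\sigma_u=Q_p(u)$.

**Lemma 3.5.**

*(i) Off the band, $\sigma_u=\sum\mathcal E(\lambda_j)\delta_{\lambda_j}$, the sum being over the eigenvalues of $L(u)$.*

*(ii) Let $u^k\in\mathcal X$ and $S^{n_k}u^k\to w$. If $N_k\to\infty$ slowly enough, and $I_k=[n_k-N_k,n_k+N_k]$, then*

$$\sigma_{u^k}-\sigma_w-\sigma_{u^k\mathbf 1_{\mathbb Z\setminus I_k}}\to0\quad\text{weakly}.$$

**Proof:** (i) The Lax operators of the truncations converge to $L(u)$ in norm, so the isolated eigenvalues converge.

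(ii) For slowly growing $N_k$, the difference $S^{n_k}u^k-w$ tends to zero in $\ell^2([-2N_k,2N_k])$. Then $S^{n_k}(u^k\mathbf 1_{I_k})\to w$ in $\ell^2$, and the right side of (3.1) for the two cuts tends to zero. This proves the claim when tested against $g_p$, which suffices. ◇

## 3.3 Reflection coefficients

For $u\in\mathcal X$ and $\operatorname{Im}\lambda>0$, let $\psi_\pm$ be the solutions of $L\psi=\lambda\psi$ which are square summable at $\pm\infty$. For any solution $\psi$, define $A_n$ and $A_n'$ by

$$\big(\psi(n),\,2b_n\psi(n+1)\big)=A_n(1,z)+A_n'(1,z^{-1}). \tag{3.6}$$

Let $R_n=A_n'/A_n$ for $\psi=\psi_+$. Let $u^{(n)}$ be the state obtained from $u$ by setting $a_j=0$ for $j\le n$ and $\beta_j=0$ for $j<n$. Then $R_n$ is the reflection coefficient of $u^{(n)}$ for waves coming from the left.

The following bound is the argument of Deift and Killip [DK].

**Lemma 3.7.** *For $u\in\mathcal X$,*

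$$\frac2\pi\int_{-1}^1\sqrt{1-\lambda^2}\,\log\frac1{1-|R_n(\lambda+i0)|^2}\,d\lambda\le\sum_{j\ge n}e_j.$$

**Proof:** For finitely supported $u$ this follows from Lemma 3.3. In general,

$$R_n=-1+\frac{z-z^{-1}}{r_n-z^{-1}},\qquad r_n=\frac{2b_n\psi_+(n+1)}{\psi_+(n)},$$

where $\operatorname{Im}r_n<0<\operatorname{Im}z^{-1}$. Thus $R_n$ is bounded, uniformly in $u$, on a rectangle above any compact subinterval of $(-1,1)$. Under truncation $r_n$ converges in the upper half plane. Hence the boundary values of $R_n$ converge weak-$*$ on such subintervals. The integrand is convex in $R_n$, so the bound passes to the limit. ◇

In particular $|R_n|<1$ almost everywhere on the band, and the same holds for the left half-line. For almost every $\lambda=\cos\theta$, $0<\theta<\pi$, we have $z=e^{-i\theta}$, and we can normalize the boundary values of $\psi_\pm$ by

$$\operatorname{Im}\big(2b_n\overline{\psi_\pm(n)}\,\psi_\pm(n+1)\big)=\mp\sin\theta.$$

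Then $|A_n|^2-|A_n'|^2=1$ for $\psi_+$. Moreover $\psi_-=\alpha(\overline{\psi_+}+R\psi_+)$ for some $\alpha$ and $R$ with

$$\tau:=|\alpha|^{-2}=1-|R|^2>0.$$

This defines $|R|$ for every state, and $|R|=|R_n|$ for the state $u^{(n)}$.

Computing the Wronskian of $\psi_+$ and $\psi_-$, we find for $G_n(\lambda)=(L-\lambda)^{-1}_{nn}$ that

$$G_n(\lambda+i0)=\frac{i}{\sin\theta}\big(|\psi_+(n)|^2+R\,\psi_+(n)^2\big),\qquad \operatorname{Im}G_n=\tau\,\frac{|\psi_+(n)|^2+|\psi_-(n)|^2}{2\sin\theta}. \tag{3.8}$$

As usual, a state is called *reflectionless* on an interval if, for every $n$, $\arg G_n(\lambda+i0)=\pi/2$ almost everywhere on that interval.

**Lemma 3.9.** *If $u^k\to w$ in $\mathcal X$ and the reflection coefficients of $u^k$ tend to zero in measure on an interval $I\subset(-1,1)$, then $w$ is reflectionless on $I$.*

**Proof:** The Lax operators converge strongly, so the bounded harmonic functions $\arg G_n$ converge in the upper half plane. Hence their boundary values converge weak-$*$. By (3.8), $|\arg G_n-\pi/2|\le\arcsin|R|$ on the band. ◇

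**Lemma 3.10.** *A state $w\in\mathcal X$ is zero or a soliton in each of the following cases.*

*(i) $w$ is reflectionless on $(-1,1)$, and $L(w)$ has at most one eigenvalue off the band.*

*(ii) $\sigma_w$ is concentrated at one point.*

**Proof:** (i) Suppose there is an eigenvalue $\lambda_1>1$, with normalized eigenfunction $\varphi$. The case $\lambda_1<-1$ is symmetric. The function $G_n$ is positive on $(-\infty,-1)$, negative on $(\lambda_1,\infty)$, and increasing on $(1,\lambda_1)$. A Herglotz function is determined by its boundary argument up to a positive factor. Therefore

$$G_n(\lambda)=-\frac1{\sqrt{\lambda^2-1}}\Big(1+\frac{\varepsilon_n}{\lambda-\lambda_1}\Big),\qquad \varepsilon_n=\sqrt{\lambda_1^2-1}\;\varphi(n)^2,$$

where $\varepsilon_n$ is identified from the residue. Expansion at infinity gives

$$a_n=\varepsilon_n,\qquad a_n^2+b_n^2+b_{n-1}^2=\tfrac12+\lambda_1\varepsilon_n.$$

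Now $\varphi$ decays exponentially and $b_n\to\frac12$, so $w$ decays exponentially. By (3.8), $R\psi_+(n)^2$ is real for all $n$, while $\psi_+(n)$ is asymptotic to a multiple of $z^n$. Hence $R=0$ almost everywhere, and $w$ is a soliton. If there is no eigenvalue, the same formulae hold with $\varepsilon_n=0$ and give $w=0$.

(ii) By (3.2), the reflection coefficients of the truncations of $w$ tend to zero in measure on $(-1,1)$. Lemmas 3.9 and 3.5 (i) reduce the claim to (i). ◇

## 3.4 Densities and currents

The next lemma says that, to second order in the amplitude, energy with parameter $\lambda$ moves with velocity $\lambda$.

**Lemma 3.11.** *For each real polynomial $p$ there are local functions $\rho_p$ and $J_p$ such that*

*(i) $\sum_n\rho_p(n)=Q_p$;*

*(ii) $\frac d{dt}\rho_p(n)=J_p(n-1)-J_p(n)$ along $\Phi_t$;*

*(iii) $\sum_nJ_p(n)$ and $Q_{\lambda p}$ have the same quadratic part at $u=0$.*

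**Proof:** It suffices to consider finitely supported states. By the Lax equation, the density $F(L)_{nn}$ has the current $2b_nF(L)_{n,n+1}$. The density $\beta_n$ has the current $a_{n+1}$, and $k(n)-k(n-1)$ has the current $-\dot k(n)$. Subtracting the value at $u=0$, we obtain a current $J$ for the local function of Lemma 3.3. It has no linear part, because $J(n-1)-J(n)$ has none.

For linear $k$ we have $\sum\dot k(n)=0$. Therefore

$$\tfrac14\sum_nJ(n)=\operatorname{tr}\big(LF(L)-L_0F(L_0)\big)-\sum_na_nF(L)_{nn}+\gamma_{-1}\sum_na_n.$$

Let $F_1'=F$ and $Y=\operatorname{tr}(F_1(L)-F_1(L_0))$. The polynomial which (3.4) attaches to $\lambda p$ is $\lambda F-F_1+\gamma_{-1}\lambda$, up to a constant. Hence

$$\tfrac14\Big(\sum_nJ(n)-Q_{\lambda p}\Big)=Y-\sum_na_n\frac{\partial Y}{\partial a_n}-\gamma_{-2}\sum_n\beta_n.$$

Write the quadratic part of $Y$ as $(\Gamma a,a)+(\Gamma'\beta,\beta)+(\Gamma''a,\beta)$, where $\Gamma,\Gamma',\Gamma''$ are finite convolutions and the first two are symmetric. The quadratic part of the last display is then $(\Gamma'\beta,\beta)-(\Gamma a,a)$.

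Both $Y$ and its linear part are conserved. So its quadratic part is conserved by the linearized flow

$$\dot a=\nabla^*\beta,\qquad\dot\beta=-\nabla a,\qquad(\nabla a)_n=a_{n+1}-a_n.$$

The terms bilinear in $a$ and $\beta$ in this statement give $\Gamma'=\Gamma$.

Taking $a$ constant on a long interval, we see that the coefficients of $\Gamma$ add up to $\frac12F'(L_0)_{00}$. Now $F'(L_0)_{00}$ is the coefficient of $\lambda^{-1}$ in $F'(\lambda)/\sqrt{\lambda^2-1}=p(\lambda)+O(\lambda^{-2})$, so it vanishes. Thus $\Gamma=\Gamma_1\nabla^*\nabla$ for a finite symmetric convolution $\Gamma_1$.

Put $k_1(n)=4\beta_n(\Gamma_1\nabla a)_n$. The quadratic part of $\sum\dot k_1(n)$ is $4(\Gamma\beta,\beta)-4(\Gamma a,a)$. Adding $k_1(n)-k_1(n-1)$ to the density and $-\dot k_1(n)$ to the current, we obtain (i)–(iii). ◇

# Chapter 4. The uniform lattice

Far from the origin, a solution of (1.3) is close to a solution of the uniform lattice over bounded time intervals. The limits which arise in this way lie only in $\ell^2$, so the asymptotic results quoted in the Introduction do not apply to them. We prove here what we need.

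Reflectionless limit points under the shift are the subject of Remling's theorem [R1]. Analogues for flows are discussed in [Ko] and [R2]. Our argument uses instead the continuity equation for $|\psi|^2$.

**Theorem 4.1.** *Let $u\in\mathcal X$, $t_k\to\infty$ and $S^{n_k}\Phi_{t_k}u\to w$. Then $w$ is zero or a soliton.*

In Sections 4.1 and 4.2 we write $u(t)=\Phi_tu$. The energy current is a local function, so a Lipschitz cutoff gives

$$\sum_{|n|\ge2N}e_n(t)\le\sum_{|n|\ge N}e_n(0)+Ct/N. \tag{4.2}$$

If $n_k/t_k$ is unbounded, it follows that $w=0$. We may therefore assume that $n_k/t_k\to\xi\in\mathbb R$.

We shall use the mirror map $(a_n,\beta_n)\mapsto(-a_{-n},\beta_{-n-1})$. It commutes with $\Phi_t$, replaces $\xi$ by $-\xi$, and turns $L$ into an operator unitarily equivalent to $-L$.

## 4.1 The continuous spectrum

**Lemma 4.3.** *The state $w$ is reflectionless on $(-1,1)$.*

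**Proof:** By the mirror symmetry it suffices to treat $(-1,1)\cap(-\infty,\xi)$. Let $\chi(\lambda)\ge0$ be continuous, with compact support in this interval.

Continue $\psi_\pm$ in time by $\dot\psi=B\psi$. For $\operatorname{Im}\lambda>0$ they remain square summable solutions of $L(t)\psi=\lambda\psi$ at $\pm\infty$ [Te, Chapter 12]. Wronskians do not depend on $t$. Hence the normalization on the band, the functions $R$ and $\tau$, and formula (3.8) persist.

For $\psi=\psi_\pm$ put

$$P_n=|\psi(n)|^2,\qquad j_n=2b_n\operatorname{Re}\big(\overline{\psi(n)}\psi(n+1)\big),\qquad Z_n=|A_n|^2+|A_n'|^2.$$

We add a superscript $\pm$ when needed. The two equations for $\psi$, together with (3.6), give

$$\dot P_n=j_{n-1}-j_n,\qquad j_{n-1}+j_n=2(\lambda-a_n)P_n,\qquad 2(1-\lambda^2)Z_n=P_n+4b_n^2P_{n+1}-2\lambda j_n. \tag{4.4}$$

By (3.8) and the spectral theorem, $\int_0^\pi\tau P_n\,d\theta\le2\pi$ for all $n$ and $t$.

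**Step 1:** Transport.

Let $\phi\ge0$ be smooth, with compact support in $(0,\infty)$. For $0\le t\le T$ write

$$[X]_t=\frac1T\sum_n\phi\Big(\frac{n-\lambda t}T\Big)X_n(t).$$

Only sites $|n|\le CT$ enter. We measure errors in $L^1(\chi\tau\,d\theta)$ and use $\sum_{|n|\le CT}|u_n|\le C\sqrt T$. The first two identities in (4.4) give

$$\frac d{dt}[P]_t=-\frac1{T^2}\sum_n\phi'\Big(\frac{n-\lambda t}T\Big)a_nP_n+O(T^{-2})=O(T^{-3/2}).$$

The last two give $[Z]_t=[P]_t+O(T^{-1/2})$. Since $[1]_t=\int\phi+O(T^{-1})$, we conclude that

$$[Z^+-1]_T=[Z^+-1]_0+O(T^{-1/2}). \tag{4.5}$$

**Step 2:** The initial time.

Let $t=0$ and $n\to+\infty$. By (3.8),

$$\int\chi\tau(P_n^++P_n^-)\,d\theta\le2\pi\,\chi(L)_{nn}\longrightarrow2\int\chi\,d\theta.$$

By Lemma 3.7, $R_n\to0$ in measure. So the coefficients (3.6) of $\psi_+$ satisfy $A_n'\to0$ and $|A_n|\to1$ in measure. Consequently

$$\tau Z_n^-=|\overline{A_n'}+RA_n|^2+|\overline{A_n}+RA_n'|^2\longrightarrow1+|R|^2=2-\tau$$

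in measure. Fatou's lemma and the relation $[Z]_0=[P]_0+O(T^{-1/2})$ now yield

$$\limsup_{T\to\infty}\int\chi\tau\,[Z^+-1]_0\,d\theta\le0.$$

As $Z_n^+-1=2|A_n'|^2\ge2|R_n|^2$, we deduce from (4.5) that $\int\chi\tau\,[\,|R_n|^2]_T\,d\theta\to0$.

**Step 3:** Conclusion.

Choose $\eta>0$ so that $\lambda<\xi-3\eta$ on the support of $\chi$. Choose $\phi$ so that $\phi(x-\lambda)=1$ for these $\lambda$ and for all $x\in[\xi-2\eta,\xi-\eta]$. Taking $T=t_k$, we find sites $n_k'\in[(\xi-2\eta)t_k,(\xi-\eta)t_k]$ such that $R_{n_k'}$, at time $t_k$, tends to zero in measure on $\{\chi>0\}$.

Since $n_k-n_k'\to\infty$, the states $u(t_k)^{(n_k')}$, shifted by $n_k$, still converge to $w$. Lemma 3.9 completes the proof. ◇

## 4.2 The eigenvalues

**Lemma 4.6.** *If $\lambda_1$ is an eigenvalue of $L(w)$ off the band, then $v(\lambda_1)=\xi$.*

**Proof:** We may assume $\lambda_1=\cosh\kappa>1$. The operator $L(w)$ is a strong limit of operators unitarily equivalent to $L(u)$. Hence $\lambda_1$ is an isolated simple eigenvalue of $L(u)$, and the spectral projections converge strongly. Let $\varphi(n,t)$ be the normalized eigenfunction, evolving by $\dot\varphi=B\varphi$. Then, for some fixed $i$, $|\varphi(n_k+i,t_k)|$ is bounded away from zero.

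Let $K$ be large and $N=\lceil Kt_k\rceil$. By (4.2), for large $k$ we have $|u_n(t)|\le CK^{-1/2}$ for $|n|\ge N/2$ and $0\le t\le t_k$. The resolvent of the half-line operator at $\lambda_1$ is then within $O(K^{-1/2})$ of the free one. Thus, for $n\ge N-1$,

$$\frac{\varphi(n+1,t)}{\varphi(n,t)}=e^{-\kappa}+O(K^{-1/2}),\qquad\text{and so}\qquad\frac{\dot\varphi(N,t)}{\varphi(N,t)}=\sinh\kappa+O(K^{-1/2}).$$

At $t=0$ the first ratio tends to $e^{-\kappa}$ as $n\to\infty$. Hence $|\varphi(N,0)|\le e^{-\kappa N+o(N)}$.

Each one-step transfer matrix differs from the free one, which has eigenvalues $e^{\pm\kappa}$, by $O(|u_n|+|u_{n-1}|)$. A product over $M$ sites therefore has norm at most $Ce^{\kappa M+C\sqrt M}$. Going from $(N,0)$ to $(N,t_k)$, and from there to $(n_k+i,t_k)$, we obtain

$$\log|\varphi(n_k+i,t_k)|\le t_k\big(\sinh\kappa-\kappa\xi+O(K^{-1/2})+o(1)\big).$$

Letting $k\to\infty$ and then $K\to\infty$ gives $\kappa\xi\le\sinh\kappa$.

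At the site $-N$ the logarithmic time derivative of $\varphi$ is $-\sinh\kappa+O(K^{-1/2})$. The same argument, started from there, gives $\kappa\xi\ge\sinh\kappa$. ◇

Since $v$ is injective, Theorem 4.1 follows from Lemmas 4.3, 4.6 and 3.10 (i).

## 4.3 Invariant measures

We shall apply Theorem 4.1 in an averaged form. Identity (4.8) below is an instance of the mass transport principle (cf. [LP, Chapter 8]).

**Corollary 4.7.** *Let $\nu$ be a Radon measure on $\mathcal X\setminus\{0\}$, invariant under $S$ and $\Phi_t$, with $\int e_0\,d\nu<\infty$. Then for every $\nu$-integrable $h$ and every $t$,*

$$\int h\,d\nu=\int\frac{e_0(u)}{H(u)}\sum_nh(S^n\Phi_tu)\,d\nu(u). \tag{4.8}$$

*Moreover $\nu$ is carried by the set of solitons.*

**Proof:** Replace $h$ by $h\circ\Phi_t$, insert $1=\sum_ne_n/H$, and shift each term. This gives (4.8).

Now let $h$ be the indicator function of a compact subset of $\mathcal X\setminus\{0\}$ which contains no soliton. On this set $\sum_{|n|\le\ell}e_n$ is bounded below, for some $\ell$. Hence the sum in (4.8) is at most $C_hH(u)$. By Theorem 4.1, for each $u$ the sum vanishes when $t$ is large. Dominated convergence gives $\int h\,d\nu=0$. ◇

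# Chapter 5. The lattice with variable masses

From now on the general assumptions hold, $u(t)$ is a solution of (1.3), and $E$ is its energy. We derive a transport equation on the scale $n\sim t$, solve it, and read off the decomposition into solitons.

## 5.1 The balance laws

Introduce the travel time $y_n$ by $y_0=0$ and $y_{n+1}-y_n=1/c_n$. Then $y_n/n\to1/c_\pm$ as $n\to\pm\infty$.

The derivatives of $\rho_p$ and the right side of (1.3) vanish at $u=0$. So Lemma 3.11 (ii) gives, for some $\ell$,

$$\frac d{dt}\rho_p(n)=c_n\big(J_p(n-1)-J_p(n)\big)+O\Big(\sum_{|i-n|\le\ell}|c_{i+1}-c_i|\sum_{|i-n|\le\ell}e_i\Big).$$

Let $\phi$ be bounded, together with its first two derivatives, and let $T\ge1$. Summation by parts yields

$$\frac d{dt}\sum_n\phi\Big(\frac{y_n}T\Big)\rho_p(n)=\frac1T\sum_n\phi'\Big(\frac{y_n}T\Big)J_p(n)+O(T^{-2})+O(\epsilon_p(t)). \tag{5.1}$$

Here $\epsilon_p$ does not depend on $T$, and $\int_0^\infty\epsilon_p\,dt<\infty$ by Theorem 2.1.

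For $\phi=1$ there is no $O(T^{-2})$ term, and we see that each $Q_p(u(t))$ converges. Hence $\sigma_{u(t)}$ converges weakly to a measure $\sigma_\infty$ of mass $E$.

## 5.2 The averaged currents

**Lemma 5.2.** *Let $p,q$ be real polynomials with $|vg_p-g_q|\le\varepsilon$ on $[-\Lambda,\Lambda]$. For $\omega\in\mathbb R$ and $0<s\le1$,*

$$\limsup_{T\to\infty}\Big|\frac1T\int_0^{sT}\sum_ne^{i\omega y_n/T}\big(J_p(n)-\rho_q(n)\big)\,dt\Big|\le C\varepsilon,$$

*where $C$ depends only on $E$.*

**Proof:** It suffices to replace $e^{i\omega y_n/T}$ by $\phi(y_n/T)$, where $\phi$ is Lipschitz and $0\le\phi\le2$. Write $J_p-\rho_q=K_2+K_3$, where $K_2$ is quadratic and $K_3$ vanishes to third order.

**Step 1:** The quadratic part.

By Lemma 3.11 (iii), $\sum K_2(n)$ is the quadratic part of $Q_{\lambda p-q}$. As $\eta\to0$, the measure $\eta^{-2}\sigma_{\eta w}$ has mass tending to $2\|w\|_2^2$, and its support shrinks to the band. On the band, $|\lambda p-q|\le\varepsilon$. Therefore

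$$\Big|\sum_nK_2(n;w)\Big|\le2\varepsilon\|w\|_2^2\qquad\text{for all }w\in\ell^2.$$

The associated symmetric bilinear form has norm at most $2\varepsilon$. Up to $O(1/T)$, the sum $\sum\phi(y_n/T)K_2(n)$ is the value of this form on the pair $\phi(y_n/T)u_n$, $u_n$. So $K_2$ contributes at most $C\varepsilon$.

**Step 2:** Two invariant measures.

Every continuous $h$ with compact support in $\mathcal X\setminus\{0\}$ is bounded by a multiple of $\sum_{|n|\le\ell}e_n$, for some $\ell$. Hence every sequence $T\to\infty$ has a subsequence along which

$$\int h\,d\nu_\pm=\lim\frac1T\int_0^{sT}\sum_{\pm n>0}\phi(y_n/T)\,h(S^nu(t))\,dt$$

exists for all such $h$. This defines Radon measures $\nu_\pm$ with $\int e_0\,d\nu_\pm\le2E$.

By Theorem 2.1, any fixed finite set of sites can be omitted from the sum. Since $\phi(y_n/T)$ varies slowly, it follows that $\nu_\pm$ is invariant under $S$.

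Fix $t'$. By the continuous dependence in Section 3.1 and the compactness of $\mathcal X$,

$$h(S^nu(t+t'))-h(\Phi_{c_\pm t'}S^nu(t))\to0\qquad\text{as }n\to\pm\infty,$$

uniformly in $t$. At each time only a bounded number of these terms are nonzero. Thus $\nu_\pm$ is also invariant under the flow $\Phi$.

**Step 3:** The cubic part.

We have $|K_3|\le C_{p,q}\big(\sum_{|n|\le\ell}e_n\big)^{3/2}$ for some $\ell$. The states with $\sum_{|n|\le\ell}e_n\le\eta$ therefore contribute $O(\sqrt\eta)$, both before and after passing to the limit. So the contribution of $K_3$ converges to $\int K_3\,d\nu_++\int K_3\,d\nu_-$.

By Corollary 4.7, $\nu_\pm$ is carried by solitons. For $w=W(\lambda,\zeta)$, the derivative of $\sum n\rho_p(n)$ along $\Phi_t$ is $\sum J_p(n)$. In the time $1/|v(\lambda)|$ the soliton moves by one site. Hence the time average of $\sum J_p(n)$ is $v(\lambda)Q_p(w)$, and the time average of $\sum(J_p-\rho_q)(n)$ is

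$$(vg_p-g_q)(\lambda)\,H(w).$$

Together with Step 1, this bounds the time average of $\sum K_3(n)$ by $C\varepsilon H(w)$. Now average (4.8) over $t$, with $h=K_3$, and use dominated convergence. We get $|\int K_3\,d\nu_\pm|\le C\varepsilon$. ◇

## 5.3 The transport equation

Given $T\ge1$ and $t\ge0$, cut $\mathbb Z$ into consecutive blocks $I$ of length $\lceil\sqrt T\rceil$. Among the $\lceil\sqrt T\rceil$ ways of doing so, take the first which minimizes the double sum in (3.1) for $u(t)$. By averaging, this sum is at most $3E/\sqrt T$.

Let $y_I$ be the travel time of the left end of $I$, and define

$$\mathcal M_{T,t}=\sum_I\delta_{y_I/T}\otimes\sigma_{u(t)\mathbf 1_I}.$$

This is a positive measure of mass $E$ in the variables $(\xi,\lambda)$. By (3.1), for bounded Lipschitz $\phi$,

$$\int\phi(\xi)g_p(\lambda)\,d\mathcal M_{T,t}=\sum_n\phi(y_n/T)\rho_p(n;u(t))+O(T^{-1/2}), \tag{5.3}$$

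uniformly in $t$. For $p=1$ we may replace $\rho_p(n)$ by $e_n$.

**Theorem 5.4.** *As $T\to\infty$, the measure $\mathcal M_{T,T}$ converges weakly to the image of $\sigma_\infty$ under the map $\lambda\mapsto(v(\lambda),\lambda)$.*

**Proof:** Fix $\omega\in\mathbb R$. For $g\in C[-\Lambda,\Lambda]$ set

$$M_T(s,g)=\int e^{i\omega\xi}g(\lambda)\,d\mathcal M_{T,sT}.$$

Take $g=g_p$, and choose $q$ as in Lemma 5.2. Integrate (5.1), with $\phi=e^{i\omega\xi}$, from a fixed time $t_0$ to $sT$. As $T\to\infty$, the boundary term at $t_0$ tends to $Q_p(u(t_0))$. Apply Lemma 5.2 and (5.3), and then let $\varepsilon\to0$ and $t_0\to\infty$. For $0<s\le1$ we obtain

$$M_T(s,g)-\int g\,d\sigma_\infty-i\omega\int_0^sM_T(s',vg)\,ds'\longrightarrow0. \tag{5.5}$$

By density, (5.5) holds for all continuous $g$.

Along any sequence $T\to\infty$, let

$$\eta(s,g)=\limsup\Big|M_T(s,g)-\int e^{i\omega sv}g\,d\sigma_\infty\Big|.$$

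Then $\eta(s,g)\le2E\|g\|_\infty$. By (5.5) and Fatou's lemma,

$$\eta(s,g)\le|\omega|\int_0^s\eta(s',vg)\,ds'.$$

Iterating, we find $\eta=0$. The claim follows from the case $s=1$ and Lévy's continuity theorem. ◇

**Corollary 5.6.** *If $t_k\to\infty$ and $S^{n_k}u(t_k)\to w\ne0$, then $w=W(\lambda,\zeta)$ is a soliton, and $n_k/t_k\to c_\pm v(\lambda)$, where $\pm$ is the sign of $\lambda$.*

**Proof:** Let $I_k$ be the block of $\mathcal M_{t_k,t_k}$ which contains $n_k$. The double sum in (3.1) tends to zero and $w\ne0$. So the distance from $n_k$ to the ends of $I_k$ tends to infinity, and $S^{n_k}(u(t_k)\mathbf 1_{I_k})\to w$.

The measures $\mathcal M_{t_k,t_k}$ are tight, so $y_{n_k}/t_k$ is bounded. Let $\xi$ be one of its limit points. By Lemma 3.5 (ii), the limit in Theorem 5.4 dominates $\delta_\xi\otimes\sigma_w$. Hence $\sigma_w$ is concentrated at the single point $\lambda$ with $v(\lambda)=\xi$. By Lemma 3.10 (ii), $w$ is a soliton with parameter $\lambda$. In particular $\xi$ does not depend on the subsequence. ◇

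## 5.4 The decomposition into solitons

**Theorem 5.7.** *Let the general assumptions hold, and let $u(t)$ be a finite-energy solution of (1.3). Then there are a finite or countable family of numbers $\lambda_j$, with $|\lambda_j|>1$ and $\sum\mathcal E(\lambda_j)\le H$, positions $\zeta_j(t)$, and a positive measure $\sigma_{\rm rad}$ on $[-c_-,c_+]$, for which (1.6)–(1.9) hold.*

**Proof:**

**Step 1:** The parameters.

We extract profiles as in the concentration-compactness method [Li]. Let $t_k\to\infty$ and $\eta>0$. Passing to subsequences, we select sequences of sites at which $|u_n(t_k)|>\eta$, whose mutual distances tend to infinity, and around which $u(t_k)$ converges. We continue as long as this is possible. The process stops after at most $C/\eta^2$ steps. By Corollary 5.6 the limits $w_i$ are solitons.

Remove slowly growing intervals around the selected sites. What remains has supremum norm at most $\eta+o(1)$. So its Lax operator has spectrum in $[-1-C\eta,1+C\eta]$ for large $k$. By Lemma 3.5 (ii),

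$$\sigma_\infty=\sum_i\sigma_{w_i}+\sigma',$$

where $\sigma'\ge0$ is supported in that interval.

Since $\eta$ is arbitrary, the part of $\sigma_\infty$ off the band has the form $\sum_j\mathcal E(\lambda_j)\delta_{\lambda_j}$. Here a value $\lambda$ occurs a finite number $d(\lambda)$ of times. We have also shown:

- every sequence $t_k\to\infty$ has a subsequence along which $d(\lambda)$ mutually separating solitons with parameter $\lambda$ appear as limits;
- no sequence has more than $d(\lambda)$ of them, again by Lemma 3.5 (ii).

**Step 2:** The positions.

For each value $\lambda$ with $d(\lambda)\ge1$, consider the infimum over real $\zeta_1,\dots,\zeta_{d(\lambda)}$ of

$$\sum_i\sum_n2^{-|n-\zeta_i|}\,|u_n(t)-W_n(\lambda,\zeta_i)|+\sum_{i\ne i'}|\zeta_i-\zeta_{i'}|^{-1}.$$

By Step 1 it tends to zero as $t\to\infty$. Choose the positions belonging to $\lambda$ so that the infimum is attained up to $1/t$. Then $u(t)-W(\lambda_j,\zeta_j(t))$ tends to zero on every window of fixed length around $\zeta_j(t)$.

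Corollary 5.6 gives the velocities in (1.6). Solitons with different parameters separate because their velocities differ. Those with equal parameters separate by construction.

**Step 3:** The supremum norm.

Suppose $|u^{[N]}_{n_k}(t_k)|\ge\eta>0$ with $t_k\to\infty$. By Step 2, $|n_k-\zeta_j(t_k)|\to\infty$ for all $j\le N$. Hence a subsequence of $S^{n_k}u(t_k)$ converges to a soliton $w$ with $|w_0|\ge\eta$, which separates from the first $N$ solitons.

By the count in Step 1, the parameter of $w$ is $\lambda_j$ for some $j>N$. Thus $\eta^2\le C\sup_{j>N}\mathcal E(\lambda_j)$, and (1.7) follows.

**Step 4:** The energy.

By Theorem 5.4 and (5.3), $\sum e_n\delta_{y_n/t}$ converges weakly to the image of $\sigma_\infty$ under $v$. Since $y_n/n\to1/c_\pm$, this is (1.9). The measure $\sigma_{\rm rad}$ is the image of the band part of $\sigma_\infty$ under $\lambda\mapsto c_\pm\lambda$, with $\pm$ the sign of $\lambda$.

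To prove (1.8), decrease $\varepsilon$ if necessary, so that neither end of $[-c_--\varepsilon,c_++\varepsilon]$ is a soliton velocity. Only finitely many solitons have velocities outside this interval, and we take $N$ large enough to include them. By (1.9), the energy in the exterior region tends to the sum of their energies.

By Step 2, fixed windows around these solitons already carry this amount, up to an error which vanishes as the windows grow. Inside the windows $u^{[N]}$ tends to zero. In the rest of the exterior region both $u$ and the solitons have small $\ell^2$ norm. This proves (1.8). ◇

# Appendix A. The light impurity

We verify by a standard bifurcation argument that the localized vibration seen in [NT] exists. So Theorems 2.1 and 5.7 fail without assumption 2.

**Theorem A.1.** *Let $m_0=m<1$ and $m_n=1$ for $n\ne0$. Then (1.3) has nonzero time-periodic solutions of arbitrarily small energy.*

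**Proof:** In the notation of Chapter 2, the equations imply

$$\frac{d^2}{dt^2}\log(1+\delta)=-\mathcal A\delta,\qquad\mathcal A=\nabla\mu\nabla^*\ge0.$$

The operator $\mathcal A$ is a positive rank-one perturbation of $\nabla\nabla^*$. Its spectrum consists of $[0,4]$ and the simple eigenvalue $\omega_0^2=4/(m(2-m))>4$.

Put $s=\omega t$. We work in the space of even, $2\pi$-periodic $H^1$ functions of $s$ with values in $\ell^2$ and with mean zero. Let $\Pi$ remove the mean. The equation becomes

$$\Pi\log(1+\delta)-\omega^{-2}\mathcal A(-\partial_s^2)^{-1}\delta=0.$$

At $\delta=0$ and $\omega=\omega_0$, its linearization acts on the coefficient of $\cos ks$ as $1-\mathcal A/(k\omega_0)^2$. For $k\ge2$ this operator has a uniformly bounded inverse. For $k=1$ it has a one-dimensional kernel, and its range is the orthogonal complement of the kernel. The $\omega$-derivative of the linearization multiplies the kernel by $2/\omega_0$, and so does not map it into the range. These are the hypotheses of the Crandall–Rabinowitz theorem [CR], which yields a curve of small nonzero solutions.

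Finally, let $\dot x_n$ be the primitive of $\mu_n(\delta_{n-1}-\delta_n)$ with mean zero, and let $2\beta_n=\log(1+\delta_n)$. Then $2\dot\beta_n-(\dot x_n-\dot x_{n+1})$ is constant in time and has mean zero, so it vanishes. Hence (1.3) holds. ◇
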